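\documentclass[11pt]{amsart}
\usepackage[left=1.0in,top=0.95in,right=1.0in,bottom=0.95in]{geometry}
\usepackage{amsmath,amsthm,amssymb,amsfonts,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Prop}[Th]{Proposition}
\theoremstyle{definition}
\newtheorem{Ex}[Th]{Example}

\newcommand{\M}{\mathcal M}
\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\Obs}{\operatorname{Obs}}

\title{Linear Series Are Unobstructed up to Codimension Linear in the Genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that outside a closed subset of $\M_g$ of codimension greater than $g/6$, every universal space of linear series $\mathcal G^r_d$ is smooth of the expected dimension. The bound does not depend on $r$ or $d$, and its order of growth is optimal. It follows from a degeneration theorem for arbitrary subvarieties of moduli: the closure of a subvariety of codimension $c\leq g/6$ contains any prescribed stable curve of genus $g-3c$ with $c$ suitable tails of genus three attached. We also derive consequences for Hilbert schemes, Brill--Noether loci, theta characteristics, and Weierstrass points.
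\end{abstract}
\maketitle

\section{Introduction}

Brill--Noether theory predicts the size of a family of linear series by counting conditions. The prediction is correct for the general curve and can be arbitrarily wrong for very special ones. Experience suggests that it remains correct for a long time as a curve is made more special, and one would like to know for how long.

Let $\mathcal G^r_d$ be the space of pairs consisting of a smooth complex curve of genus $g$ and a $g^r_d$ on it. Its expected dimension is $3g-3+\rho$, where $\rho=\rho(g,d,r)=g-(r+1)(g-d+r)$. Call a curve \emph{obstructed} if it carries a linear series, of any degree and dimension, at which $\mathcal G^r_d$ fails to be smooth of this dimension. The obstructed curves form a closed subset $\Obs_g\subset\M_g$. The Gieseker--Petri theorem \cite{Gi} shows that this subset is proper. At the other extreme, the spaces $\mathcal G^r_d$ satisfy Murphy's law \cite{Va}.

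Much less is known in between. Pencils are always unobstructed \cite{AC}. In arbitrary dimension, Eisenbud and Harris \cite{EH3} and Edidin \cite{Ed} confirmed the dimension count for $\rho=-1$ and $\rho=-2$. For $-\rho$ up to about $g$, degeneration to chains of elliptic curves produces a component of the expected dimension \cite{Pf,Te}. On the tropical side, Mascuch and Teixidor i Bigas construct loci of prescribed gonality and expected codimension among chains of genus-two bananas \cite{MT}. Such constructions only see the components that reach the chosen degenerate curves. To control every component, one has to know which degenerations an unknown subvariety of $\M_g$ is forced to have.

It has long been expected that components of small codimension in moduli behave as predicted. See \cite[Chapter~1]{HMo} for Hilbert schemes, \cite{Ke} for counterexamples to the originally proposed range, and \cite[Section~2]{Pf} for the expectation that the first failures occur in codimension proportional to $g$. We prove this expectation, for smoothness as well as for dimension.

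\begin{Th}\label{thm:main}
For every $g\geq6$,
\[\frac g6<\codim\Obs_g\leq\frac g2+2.\]
In particular, every component of $\mathcal G^r_d$ whose image in $\M_g$ has codimension at most $g/6$ is generically smooth of dimension $3g-3+\rho$.
\end{Th}

The upper bound is an elementary example, and the content of the theorem is the lower bound. We do not determine the best constant, which we expect to be $1/2$.

The lower bound comes from a statement in which linear series play no role. A \emph{good tail} is a smooth pointed curve $(B,P)$ of genus three such that $4P$ is not a canonical divisor.

\begin{Th}\label{thm:degeneration}
Let $Z\subset\M_{g,1}$ be an irreducible closed subvariety of codimension $c$, where $1\leq c\leq g/6$. For every stable pointed curve $(X,p,x_1,\dots,x_c)$ of genus $g-3c$, there are good tails $B_1,\dots,B_c$ such that the pointed curve obtained by attaching $B_i$ to $X$ at $x_i$ lies in the closure of $Z$.
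\end{Th}

Thus the $c$ conditions defining $Z$ can be distributed among $c$ small tails, leaving the rest of the curve unconstrained. The proof has two parts. The class of $Z$ in cohomology is nonzero, so Harer stability forces $Z$ to acquire tails of genus three. We then move one condition onto each tail. If this were impossible, the equations of $Z$ near the boundary would single out an affine or projective connection on each curve of genus three, depending holomorphically on moduli. No such choice exists.

To deduce Theorem~\ref{thm:main}, we take $X$ to be a chain of rational curves with elliptic tails and follow an obstruction along the chain. This gives a stronger, pointed version of the theorem, and with it the results on Hilbert schemes, theta characteristics, and Weierstrass points in Corollaries~\ref{cor:hilbert}--\ref{cor:weierstrass}.

Several of the ingredients have precedents. Forcing a Brill--Noether locus to meet test families in the boundary is the method of \cite{EH3,Ed} in codimensions one and two. The effect of changing a local coordinate in a plumbing is an instance of the Virasoro action on moduli \cite{BS}, and our first-order obstruction is close to the one behind Keel's examples of nef line bundles that are not semiample \cite{Keel}. Tracking the order of a tensor along a chain is the idea of the Eisenbud--Harris proof of the Gieseker--Petri theorem \cite{EH1}.

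Section~\ref{sec:prelims} translates obstructions into relations among sections and constructs complete families of good tails. In Section~\ref{sec:splitting}, we show that a subvariety of small codimension acquires tails. In Section~\ref{sec:moving}, we move conditions onto them and prove Theorem~\ref{thm:degeneration}. Section~\ref{sec:combs} contains the proof of Theorem~\ref{thm:main}, and Section~\ref{sec:applications} contains the applications.

\section{Preliminaries}\label{sec:prelims}

We work over $\mathbb C$. Moduli spaces are regarded as smooth stacks, and cohomology has rational coefficients.

\subsection{Petri Relations}
Let $L$ be a line bundle on a smooth curve $C$, and put $M=\omega_C\otimes L^{-1}$. A finite sum $\Psi=\sum s_i\otimes t_i$, where the $s_i$ and $t_i$ are rational sections of $L$ and $M$, is a rational section of $L\boxtimes M$ on $C\times C$.

\begin{Def}
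A \emph{Petri relation} is a nonzero tensor $\Psi$ that vanishes to order at least two along the diagonal. In local frames, the conditions are $\sum s_it_i=0$ and $\sum s_i't_i=0$.
\end{Def}

The tangent space to $\mathcal G^r_d$ at $(C,L,V)$ has dimension $3g-3+\rho+\dim\ker\mu$, where $\mu$ restricts $V\otimes H^0(M)$ to the first-order neighborhood of the diagonal, and every component has dimension at least $3g-3+\rho$. See \cite{AC} and \cite[Chapter~XXI]{ACG}. Hence $C$ is obstructed if and only if $H^0(L)\otimes H^0(M)$ contains a Petri relation for some $L$.

\begin{Ex}\label{ex:gonal}
Let $k=\lfloor(g+3)/4\rfloor$, and let $x,y\in H^0(A)$ span a basepoint-free pencil of degree $k$. Since $h^0(A^4)\geq5$, Riemann--Roch gives a nonzero section $\eta$ of $\omega_C\otimes A^{-4}$. Then $(x\otimes y-y\otimes x)^2(1\otimes\eta)$ is a Petri relation for $L=A^2$. Thus $\Obs_g$ contains the $k$-gonal locus, whose codimension is $g-2k+2\leq g/2+2$.
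\end{Ex}

\subsection{The Order of a Tensor}
Choose a coordinate $z$ centered at $P\in C$, a frame $e$ of $L$, and the frame $e^{-1}dz$ of $M$. A nonzero tensor expands as $\Psi=\sum c_{ij}z_1^iz_2^j$. Its \emph{order} $\ord_P\Psi$ is the least $a=i+j$ that occurs, and its \emph{leading polynomial} is the Laurent polynomial $\sum_{i+j=a}c_{ij}u^i$. Suppose $\Psi$ is written in bases $s_i$ and $t_j$, each having distinct orders at $P$. Then $\ord_P\Psi$ is the least order of a form $s_it_j$ that occurs, and the terms attaining it correspond to the monomials of the leading polynomial.

\begin{Lemma}\label{lem:diagonal}
Suppose that $\Psi$ vanishes to order exactly $m$ along the diagonal.
\begin{enumerate}[label=(\roman*)]
\item The leading polynomial at $P$ vanishes to order at least $m$ at $u=1$, and so has at least $m+1$ monomials.
\item The $m$-th normal derivative of $\Psi$ is a nonzero rational section of $\omega_C^{m+1}$ of order at least $\ord_P\Psi-m$ at $P$.
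\end{enumerate}
\end{Lemma}

\begin{proof}
Each homogeneous part of the expansion is a Laurent polynomial divisible by $(z_1-z_2)^m$. A nonzero Laurent polynomial with at most $m$ monomials cannot vanish to order $m$ at $1$, by the Vandermonde determinant.
\end{proof}

For $p\in C$, the tensors that have poles only at $p$ and have nonnegative order there form the space
\[\mathcal P(L,p)=\sum_{k\in\mathbb Z}H^0(L(kp))\otimes H^0(M(-kp)).\]
Let $\Obs_{g,1}\subset\M_{g,1}$ be the locus where some $\mathcal P(L,p)$ contains a Petri relation. After twisting we may take $\deg L=g-1$, and then $\mathcal P(L,p)\subset H^0(L(gp))\otimes H^0(M(gp))$. The relations in question form a closed subset of a projective bundle over the universal Picard variety, so $\Obs_{g,1}$ is closed. The same argument shows that $\Obs_g$ is closed. The preimage of $\Obs_g$ is contained in $\Obs_{g,1}$.

\subsection{Partitions}
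Let $(B,P)$ be a smooth pointed curve of genus $\gamma$, and let $\deg L=\gamma-1$. Write $o_0>o_1>\cdots$ for the orders at $P$ of the rational sections of $L$ that are regular away from $P$, and $o'_0>o'_1>\cdots$ for those of $M$. By Riemann--Roch, there is a partition $\nu=(\nu_0,\nu_1,\dots)$, with conjugate $\nu'$, such that $o_i=\nu_i-i-1$ and $o'_j=\nu'_j-j-1$. See \cite[Section~3]{Pf}. Thus
\begin{equation}\label{eq:hook}
o_i+o'_j=(\nu_i-j)+(\nu'_j-i)-2.
\end{equation}
This number is nonnegative if $(i,j)$ is a box of $\nu$. Otherwise it is at most $-2$, with equality exactly when $(i,j)$ is a box that can be added to $\nu$.

\begin{Lemma}\label{lem:partitions}
On an elliptic curve, $|\nu|\leq1$. On a good tail, either $\nu$ is a hook with at most four boxes (possibly empty), or $\nu=(2,2)$ and $L\cong M$ is the hyperelliptic bundle.
\end{Lemma}

\begin{proof}
We have $\nu_0,\nu'_0\leq\gamma$, which gives the first statement. In genus three, a hook with five boxes forces $L\cong M\cong\mathcal O(2P)$, and this is excluded. If $\nu$ is not a hook, then $h^0(L)\geq2$, so $L\cong M$ is the hyperelliptic bundle. On a good tail $P$ is not a hyperelliptic Weierstrass point, so $\nu_0=\nu'_0=2$.
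\end{proof}

\subsection{Test Curves}
A \emph{test curve} is an irreducible complete curve $\Gamma\subset\M_{3,1}$ that consists of good tails and meets every divisor of $\M_{3,1}$.

\begin{Lemma}\label{lem:test-curves}
Any two good tails lie on a test curve.
\end{Lemma}

\begin{proof}
We may work with coarse spaces. The boundary of $\M_3$ in its Satake compactification has codimension two. Intersecting five general hypersurfaces of large degree through the two underlying curves gives an irreducible complete curve $R\subset\M_3$ that meets every divisor and contains a general point. Its preimage $S\subset\M_{3,1}$ is an irreducible projective surface. Every divisor of $\M_{3,1}$ either surjects onto $\M_3$ or is the preimage of a divisor, and therefore contains a curve of $S$.

A curve of genus three has finitely many points $P$ with $4P$ canonical, and a general one has none. So only finitely many points of $S$ are not good. Take for $\Gamma$ a general hypersurface section of $S$ of large degree through the two given points.
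\end{proof}

\section{Splitting Off a Tail}\label{sec:splitting}

We first show that subvarieties of small codimension are visible in cohomology. Write $\lambda_i$ for the Chern classes of the Hodge bundle.

\begin{Lemma}\label{lem:nonzero-class}
An irreducible closed subvariety of codimension $c\leq g-3$ in $\M_g$ or $\M_{g,1}$ has nonzero cohomology class.
\end{Lemma}

\begin{proof}
Let $Z\subset\M_g$. If $[Z]=0$, then $[\overline Z]$ is a sum of classes pushed forward from the normalized boundary divisors \cite[Corollaire~8.2.8]{De}. The class $\lambda_g\lambda_{g-1}$ vanishes on these divisors \cite{Fa}. It therefore suffices to show that
\[\int_{\overline Z}\lambda_g\lambda_{g-1}\lambda_1^{g-2-c}>0.\]
This number is the integral over $Z$ of the corresponding product of Chern forms of the Hodge metric \cite[Section~5]{Ko}.

Let $\omega_1,\dots,\omega_g$ be an orthonormal basis of $H^0(\omega_C)$, and regard quadratic differentials as $(1,0)$-forms on $\M_g$ at $C$. Up to normalization, the curvature matrix has entries $\sum_k(\omega_i\omega_k)\wedge\overline{(\omega_j\omega_k)}$. Expanding its principal minors by Wick's formula shows that the $m$-th Chern form is a positive multiple of
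\[\sum_{|I|=m}\int_{v\in H^0(\omega_C)}\ \bigwedge_{i\in I}\sqrt{-1}\,(v\omega_i)\wedge\overline{(v\omega_i)},\]
where $v$ is integrated against Gaussian measure. Our integrand is thus nonnegative on $Z$. It is positive at a smooth point $C$ provided that, for some $v$, $v'$, and $j$, the $2g-1$ differentials $v\omega_i$ and $v'\omega_{i'}$ with $i'\neq j$ are independent in $T_C^*Z$ and can be completed to a basis by products $\omega_k\omega_l$.

Take $C$ general in $Z$, so that it is not hyperelliptic, and write $T_C^*Z=H^0(\omega_C^2)/N$ with $\dim N=c$. Let $D$ be a sum of $g-2$ general points, and let $v,v'$ be a basis of $H^0(\omega_C(-D))$. By the basepoint-free pencil trick, $vH^0(\omega_C)+v'H^0(\omega_C)$ has dimension $2g-1$. It lies in $H^0(\omega_C^2(-D))$, which meets $N$ trivially because $D$ is general and $c\leq g-2$. This gives the required independence for a suitable $j$, and Noether's theorem provides the rest of the basis.

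Now let $Z\subset\M_{g,1}$, and let $\pi$ be the proper map to $\M_g$. Either $\pi_*[Z]$ or $\pi_*(c_1(\omega_\pi)[Z])$ is a nonzero multiple of $[\pi(Z)]$, so $[Z]\neq0$.
\end{proof}

For the rest of this section and the next, let $n\geq1$ and $h\geq2$. Attaching a tail of genus three at the last marked point identifies $\Delta=\M_{h,n+1}\times\M_{3,1}$ with a boundary stratum of $\Mbar_{h+3,n}$. For a closed subvariety $Y\subset\M_{h+3,n}$ and a complete subvariety $\Gamma\subset\M_{3,1}$, let $Y_\Gamma\subset\M_{h,n+1}$ be the projection of $\overline Y\cap(\M_{h,n+1}\times\Gamma)$. It is closed. When $\Gamma$ is a single tail $B$, we write $Y_B$. If $Y$ is irreducible of codimension $c$, then every component of $\overline Y\cap\Delta$ has codimension $c$ in $\Delta$.

\begin{Prop}\label{prop:splitting}
Let $Y\subset\M_{h+3,n}$ be irreducible of codimension $c\leq h/3$, with nonzero cohomology class. For a general tail $B$, some component of $Y_B$ has codimension $c$ and nonzero class in $H^{2c}(\M_{h,n+1})$.
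\end{Prop}

\begin{proof}
Write $\operatorname{Mod}_{h,b}^n$ for the pure mapping class group in genus $h$ with $b$ boundary components and $n$ marked points. By Harer stability \cite{Har}, in the range due to Boldsen and Randal-Williams \cite[Theorem~1.1]{Wa}, the relative homology of $\operatorname{Mod}_{h,n+1}\to\operatorname{Mod}_{h+3,n}$ vanishes in degrees at most $2h/3$. The classifying spaces of these groups are the homotopy fibers of the maps from $B\operatorname{Mod}^n_{h,1}$ and $B\operatorname{Mod}^n_{h+3}$ to $(\mathbb{CP}^\infty)^n$ given by the tangent lines at the marked points. By the relative Serre spectral sequence, the same vanishing holds for $\operatorname{Mod}^n_{h,1}\to\operatorname{Mod}^n_{h+3}$. This map is therefore injective on $H^{2c}$.

The normal circle bundle of $\Delta$ over $\M_{h,n+1}\times\{B\}$ is a classifying space for $\operatorname{Mod}^n_{h,1}$, and pushing it off the boundary realizes the map just considered. So the pullback of $[\overline Y]$ to the circle bundle is nonzero. Hence so is its restriction to $\M_{h,n+1}\times\{B\}$. For general $B$, all components of $Y_B$ have codimension $c$, and this restriction is a linear combination of their classes.
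\end{proof}

\section{Moving Conditions to the Tails}\label{sec:moving}

An affine connection on a curve assigns to each local coordinate $w$ a holomorphic function $f_w$ such that $f_{w'}\,dw'/dw-f_w$ is a fixed nonzero multiple of $\frac d{dw}\log\frac{dw'}{dw}$. For a projective connection, $f_{w'}(dw'/dw)^2-f_w$ is a fixed nonzero multiple of the Schwarzian derivative of $w'$ with respect to $w$. In a family of curves, either kind of connection along the fibers is a section of an affine bundle on the total space.

\begin{Lemma}\label{lem:no-connection}
Let $U\subset\M_{3,1}$ be the complement of a closed subvariety of codimension at least two. There is no holomorphic affine or projective connection on $U$ along the fibers of $\M_{3,1}\to\M_3$.
\end{Lemma}

\begin{proof}
By Hartogs' theorem, a connection would extend to all of $\M_{3,1}$. An affine connection on a fiber is a holomorphic connection on its canonical bundle, which has nonzero degree.

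Suppose there is a projective connection, and pull it back to a nonisotrivial smooth family $f:S\to R$ over a complete curve. The projective vector fields on the fibers give a connection along the fibers on the bundle $J$ of relative $2$-jets of $T_{S/R}$. The Atiyah class of $J$ then comes from $H^1(S,\operatorname{End}J\otimes f^*\Omega_R)$. Its square vanishes, so $\operatorname{ch}_2(J)=0$. But $J$ has graded pieces $T_{S/R}$, $\mathcal O_S$, and $\omega_{S/R}$, so $\operatorname{ch}_2(J)=\omega_{S/R}^2=12\deg\lambda_1>0$.
\end{proof}

The next proposition says that a proper subvariety cannot be indifferent to the moduli of a tail.

\begin{Prop}\label{prop:obstruction}
Let $Y\subset\M_{h+3,n}$ be irreducible of codimension $c\geq1$, and suppose that $\overline Y\cap\Delta$ has a component of the form $A\times\M_{3,1}$. Then it has another component $F$ whose fiber over a general point of $A$ contains a divisor of $\M_{3,1}$.
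\end{Prop}

\begin{proof}
Suppose not, and fix a general point $a_0\in A$. There is then an open set $U\subset\M_{3,1}$, with complement of codimension at least two, such that $\overline Y\cap\Delta$ equals $A\times\M_{3,1}$ near every point of $\{a_0\}\times U$.

\smallskip
\emph{Plumbing charts.} Let $\mathcal A_0$ be a Kuranishi space for the $n$-pointed curve underlying $a_0$, and fix a relative coordinate $z$ on its universal curve near the attaching point. A Kuranishi space for $a_0$ is $\mathcal A=\mathcal A_0\times\{|\zeta|<\delta\}$, where the attaching point is $z=\zeta$. Write $\tau_s$ for the translation $\zeta\mapsto\zeta+s$.

Let $b$ range over a small chart of $U$, and let $w$ be a holomorphic family of coordinates centered at the marked points of the tails. Gluing by $(z-\zeta)w=q$ gives a curve $\varphi_w(a,b,q)$, and these curves form a Kuranishi family along $q=0$. Every change of $w$ is a composite of changes of the following two kinds, whose coefficients are holomorphic functions of $b$.
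\begin{enumerate}[label=(\Alph*)]
\item If $w'=\ell w/(1+\alpha w)$, then $(z-\zeta)w=q$ is equivalent to $(z-\zeta+\alpha q)w'=\ell q$. Thus
\[\varphi_w(a,b,q)=\varphi_{w'}(\tau_{-\alpha q}a,\,b,\,\ell q).\]
\item If $w'=w+\beta w^3+O(w^4)$, then $\varphi_w=\varphi_{w'}\circ\Phi$, where
\[\Phi=\operatorname{id}+\beta q^2\sigma+O(q^3)\]
and $\sigma$ is the vector field on $\mathcal A$ whose Kodaira--Spencer class is, up to a universal sign, the Schiffer cocycle $(z-\zeta)^{-1}\partial_z$.
\end{enumerate}
To verify (B), interpolate by $w_t=(1-t)w+tw'$. On a fixed annulus around $\zeta$, the $t$-derivative of the gluing map $z=\zeta+q/w_t$ is
\[-q\,\frac{w'-w}{w_t^2}\,\partial_z=-q^2\Big(\frac{\beta}{z-\zeta}+O(q)\Big)\partial_z.\]
Taking Kodaira--Spencer classes and integrating in $t$ gives the formula.

\smallskip
\emph{Averages.} Choose coordinates $(x,y)$ on $\mathcal A$ in which $A=\{x=0\}$, where $x=(x_1,\dots,x_c)$. In a plumbing chart, $\overline Y$ has pure codimension $c$ and meets $q=0$ exactly in $x=0$. It is therefore locally a finite branched cover of $(y,b,q)$-space. The average of $x$ over the sheets is holomorphic, with an expansion
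\[q\,\xi_1(y,b)+q^2\xi_2(y,b)+\cdots.\]
We compare these coefficients with the coefficients $\xi'_1,\xi'_2$ obtained from another coordinate $w'$. It suffices to do so at a general point of $q=0$. There, each branch of $\overline Y$ is given by a convergent series $x=X(y,b,q^{1/m})$ without constant term, and $m$ does not depend on the chart. In particular, changing $y$ and $b$ by $O(q^k)$ and $q$ by $O(q^{k+1})$ changes $X$ only by $O(q^{k+1/m})$.

\smallskip
\emph{First order.} Under (A) we obtain $\ell\xi'_1=\xi_1-\alpha\,\partial_\zeta x$, where $\partial_\zeta x$ is evaluated on $A$. Under (B), $\xi_1$ is unchanged. If some $\partial_\zeta x_i$ were nonzero at $a_0$, the $i$-th entry of $\xi_1(a_0,\cdot)$ would be an affine connection on $U$, contrary to Lemma~\ref{lem:no-connection}. Thus $\partial_\zeta$ is tangent to $A$ at a general point, and $A$ is the preimage of a subvariety $A_0\subset\M_{h,n}$ of codimension $c$.

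\smallskip
\emph{Second order.} We may now take $y=(y_0,\zeta)$, where $(x,y_0)$ are coordinates on $\mathcal A_0$. Then (A) preserves $x$ and the fibers of the projection. Putting $v=\partial_\zeta\xi_1$, it gives
\[\ell\xi'_1=\xi_1,\qquad\ell^2\xi'_2=\xi_2+\alpha v,\]
while (B) gives
\[\xi'_1=\xi_1,\qquad\xi'_2=\xi_2+\beta\,\sigma(x).\]
Evaluate at $a_0$. The entries of $v\,dw$ are well-defined $1$-forms on $U$ along the fibers of $\M_{3,1}\to\M_3$. Let $\dot v$ be the $w$-derivative of their coefficients. It satisfies $\ell^2\dot v'=\dot v+2\alpha v$ under (A) and is unchanged under (B). Hence $T=\xi_2-\dot v/2$ satisfies
\[\ell^2T'=T\ \text{ under (A)},\qquad T'=T+\beta\,\sigma(x)\ \text{ under (B)}.\]
The Schwarzian derivative at the marked point is $0$ in case (A) and $6\beta$ in case (B). If some $\sigma(x_i)$ were nonzero at $a_0$, the $i$-th entry of $T$ would be a projective connection on $U$, again contrary to Lemma~\ref{lem:no-connection}.

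It follows that, at a general point $(C,p_1,\dots,p_n)$ of $A_0$, the Schiffer variation at a general point of $C$ is tangent to $A_0$. A conormal vector to $A_0$ is then a section of $\omega_C^2(\sum p_i)$ that vanishes at a general point, and so is zero. This contradicts $c\geq1$.
\end{proof}

\begin{Cor}\label{cor:moving}
Let $Y\subset\M_{h+3,n}$ be irreducible of codimension $c\geq1$, let $B$ be a good tail, and let $A$ be a component of $Y_B$. Then there is a test curve $\Gamma$ such that $A$ lies in an irreducible closed subvariety of $Y_\Gamma$ of codimension at most $c-1$.
\end{Cor}

\begin{proof}
We have $\codim A\leq c$. If the inequality is strict, any test curve through $B$ will do, so assume $\codim A=c$. For every component $F$ of $\overline Y\cap\Delta$ and every test curve $\Gamma$, each component of $F\cap(\M_{h,n+1}\times\Gamma)$ has dimension at least $\dim A+1$. It suffices to find such a component, different from $A\times\Gamma$, whose projection contains $A$. The projection is then strictly larger than $A$.

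Suppose first that $A\times\M_{3,1}\not\subset\overline Y$. Choose a good tail $B'$ with $A\times\{B'\}\not\subset\overline Y$ and a test curve through $B$ and $B'$. Any component containing $A\times\{B\}$ has the required property.

Otherwise, $A\times\M_{3,1}$ is a component of $\overline Y\cap\Delta$. Let $F$ be given by Proposition~\ref{prop:obstruction}, and choose a test curve $\Gamma$ through a good tail $B'$ with $A\times\{B'\}\not\subset F$. Since $\Gamma$ meets every divisor, the projection of $F\cap(\M_{h,n+1}\times\Gamma)$ contains $A$. So does the projection of one of its components, and this component is not $A\times\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:degeneration}]
Put $Z_0=Z$. Its class is nonzero by Lemma~\ref{lem:nonzero-class}. Since $g-3c\geq3c$, we can apply Proposition~\ref{prop:splitting} $c$ times. For $1\leq j\leq c$, we obtain a good tail $B_j^0$ and an irreducible subvariety $Z_j\subset\M_{g-3j,j+1}$ with $Z_j\subset(Z_{j-1})_{B_j^0}$.

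We next construct test curves $\Gamma_j$ and irreducible closed subvarieties $Y_j\subset\M_{g-3j,j+1}$, starting from $Y_0=Z$, such that
\[Z_j\subset Y_j\subset(Y_{j-1})_{\Gamma_j},\qquad\codim Y_j\leq c-j.\]
If $Y_{j-1}$ is the whole moduli space, take $Y_j$ to be the whole moduli space and $\Gamma_j$ arbitrary. Otherwise, $Z_j\subset(Y_{j-1})_{B_j^0}$ because $Z_{j-1}\subset Y_{j-1}$. Applying Corollary~\ref{cor:moving} to a component containing $Z_j$ gives $\Gamma_j$ and $Y_j$.

In the end $Y_c=\M_{g-3c,c+1}$. Since $\Gamma_j$ is complete, every stable curve in $\overline Y_j$ becomes a curve in $\overline Y_{j-1}$ when a suitable tail from $\Gamma_j$ is attached. Starting with $X\in\overline Y_c$ and attaching $c$ tails gives a curve in $\overline Z$.
\end{proof}

\section{Petri Relations on Combs}\label{sec:combs}

A \emph{comb} is a stable pointed curve built from a chain of smooth rational curves $Y_1,\dots,Y_N$ as follows. The marked point $p$ lies on $Y_1$. Each $Y_i$ carries one tail, which is either a smooth elliptic curve or a good tail. The last component $Y_N$ carries one further smooth elliptic tail. Thus each $Y_i$ has three special points.

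\begin{Prop}\label{prop:comb}
No comb lies in the closure of $\Obs_{g,1}$.
\end{Prop}

We begin by showing that a relation on a good tail must have a large pole.

\begin{Lemma}\label{lem:tail}
Let $(B,P)$ be a good tail, and let $\Psi$ be a Petri relation on $B$ with poles only at $P$. Then $\ord_P\Psi\leq-3$. If equality holds, the leading polynomial vanishes to order exactly two at $1$.
\end{Lemma}

\begin{proof}
Twist so that $\deg L=2$, and write $\Psi$ in bases $s_i,t_j$ of orders $o_i,o'_j$. Put $a=\ord_P\Psi$. By Lemma~\ref{lem:diagonal}, at least three pairs $(i,j)$ satisfy $o_i+o'_j=a$, and among these pairs $j$ decreases as $i$ increases. If $a\geq0$, they are boxes of $\nu$, so $\nu\supset(3,2,1)$, contrary to Lemma~\ref{lem:partitions}. The value $a=-1$ is excluded by \eqref{eq:hook}.

Suppose that $a=-2$. Then three different boxes can be added to $\nu$. After possibly interchanging $L$ and $M$, we have $\nu=(2,1)$ or $\nu=(3,1)$. Hence $\Psi=\sum_{i=0}^2s_i\otimes\eta_i$, where $s_i\in H^0(L(3P))$ and $\eta_i\in H^0(M(4P))$. The relation says that $[\eta_0:\eta_1:\eta_2]$ is the tangent line to the plane curve $[s_0:s_1:s_2]$. So the Gauss map of this plane curve is given by a series of degree at most six.

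If $[s_0:s_1:s_2]$ is birational, its image has degree $d\in\{4,5\}$. Its Gauss map is given by a basepoint-free series of degree $2d+4-\kappa$, where the total ramification $\kappa$ is at most $\binom{d-1}2-3$. This degree is at least $11$, a contradiction. Otherwise, the map is a double cover of a conic. The orders $o_1=-1$ and $o_2=-3$ are not consecutive, so the cover is ramified at $P$. Then $4P$ is canonical, which is also a contradiction.

Finally, suppose that $a=-3$ and that the leading polynomial vanishes to order at least three at $1$. It has at least four monomials, so $o_1+o'_2\geq-3$ and $o_2+o'_1\geq-3$. Equivalently, $\nu_1+\nu'_2\geq2$ and $\nu_2+\nu'_1\geq2$. No hook with at most four boxes satisfies both inequalities. Thus $\nu=(2,2)$, and we may identify $L$ with $M$ and $s_i$ with $t_i$. The orders are $1,0,-3,-4,\dots$, so the leading polynomial has exactly four monomials and vanishes to order exactly three.

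Subtract from $\Psi$ its image under the exchange of factors. Since three is odd, the part of degree $-3$ of the difference is nonzero and is divisible by $(z_1-z_2)^3$, so it again contains all four monomials. After scaling, we obtain a Petri relation
\[s_0\wedge s+s_1\wedge s_2,\qquad s\in\langle s_1,s_2,s_3\rangle.\]
Put $x=s_1/s_0$ and $y=s_2/s_0$. Then $x$ is the hyperelliptic map, with poles at $P$ and its conjugate $\overline P$, while $y$ has a pole of order four at $P$ and at most a simple pole at $\overline P$. The relation reads $d(s/s_0)+x\,dy-y\,dx=0$, or
\[2y\,dx=dF,\qquad F=s/s_0+xy.\]
Write $B\setminus\{P,\overline P\}$ as $v^2=Q(x)$ with $\deg Q=8$. The function $F$ is regular on this affine curve and has poles of order at most five, so $F=f(x)+k(x)v$ with $\deg k\leq1$. Since $dF/dx=2y$ is regular at the eight ramification points, $k$ vanishes at every root of $Q$. Hence $k=0$ and $y$ is a polynomial in $x$. This contradicts its pole orders.
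\end{proof}

Now suppose that a comb lies in the closure of $\Obs_{g,1}$. Choose a curve in this closure that passes through the comb and meets $\Obs_{g,1}$. After a finite base change and completion, we have a stable family $\mathcal X$ over $\mathbb C[[\varepsilon]]$, together with a line bundle $L$ of degree $g-1$ and a Petri relation $\Psi\in\mathcal P(L,p)$ on its smooth generic fiber. The comb is of compact type, so $L$ extends to a line bundle $\mathcal L$ of degree $\gamma-1$ on each tail of genus $\gamma$.

Put $V=H^0(L(gp))$ and $V'=H^0(M(gp))$. For a component $Y$ of the comb, the sections regular at the generic point of $Y$ form lattices in $V$ and $V'$, as in \cite{EH2}. Their reductions are spaces $V_Y$ and $V'_Y$ of rational sections of $\mathcal L|_Y$ and $\omega_Y\otimes\mathcal L^{-1}|_Y$, with poles only at special points. Scaling $\Psi$ by a power of $\varepsilon$ and reducing gives a Petri relation $\Psi_Y\in V_Y\otimes V'_Y$. We have $\ord_p\Psi_{Y_1}\geq0$.

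\begin{Lemma}\label{lem:node}
Let $P$ be a node joining components $Y$ and $B$.
\begin{enumerate}[label=(\roman*)]
\item $\ord_P\Psi_Y\neq-1$.
\item $\ord_P\Psi_Y+\ord_P\Psi_B\geq-2$. If equality holds, the two leading polynomials vanish to the same order at $1$.
\item Suppose that $B$ is a tail and $\mathcal L|_B$ has partition $\nu$. For any $k$-dimensional subspaces of $V_Y$ and $V'_Y$, the $2k$ orders of vanishing at $P$ have sum at least $k(k-1)-2|\nu|$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The vanishing cycle at $P$ bounds a subsurface not containing $p$, so a form with poles only at $p$ has zero period along it. Hence no product of an element of $V_Y$ and an element of $V'_Y$ has a residue at $P$. This gives (i).

Write the node as $zw=\varepsilon^l$, where $z$ is a coordinate on $Y$. Use a frame $e$ of $\mathcal L$ and the frame $e^{-1}dz/z$ to expand $\Psi=\sum c_{ij}z_1^iz_2^j$, with $c_{ij}\in\mathbb C((\varepsilon))$. Let $v_d$ be the least valuation of a coefficient with $i+j=d$. Then $d=\ord_P\Psi_Y+1$ is the least index minimizing $v_d$, and $d'=-\ord_P\Psi_B-1$ is the greatest index minimizing $v_{d'}+ld'$. The inequalities $v_d\leq v_{d'}$ and $v_{d'}+ld'\leq v_d+ld$ give $d'\leq d$. If $d=d'$, both leading polynomials are formed from the coefficients of degree $d$ and valuation $v_d$. They then agree up to a monomial factor and the substitution $u\mapsto u^{-1}$. This proves (ii).

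For a single section, the same argument shows that the orders of its reductions on $Y$ and $B$ have sum at least $0$ for $V$, and at least $-2$ for $V'$. Choose a basis of $V$ that diagonalizes the two lattices. At most $i$ of its members have order greater than $o_i$ on $B$, so at most $i$ have order less than $-o_i$ on $Y$. Thus the increasing sequence of orders of $V_Y$, and of any subspace, is bounded below termwise by $(-o_i)$. Likewise, that of $V'_Y$ is bounded below by $(-o'_i-2)$. Since $-o_i-o'_i-2=2i-\nu_i-\nu'_i$, summing over $0\leq i<k$ gives (iii).
\end{proof}

\begin{Lemma}\label{lem:spine}
Let $Y=Y_i$. Let $R$ be the node where it meets its tail $B$, and let $P$ and $Q$ be its other special points. Then $\ord_P\Psi_Y$ and $\ord_Q\Psi_Y$ are not both nonnegative.
\end{Lemma}

\begin{proof}
Suppose that they are, and let $m\geq2$ be the order of $\Psi_Y$ along the diagonal. Choose bases of $V_Y$ and $V'_Y$ with distinct orders at both $P$ and $Q$. Let $s_1\otimes t_1,\dots,s_k\otimes t_k$ be the terms of $\Psi_Y$ of least order at $P$. The $s_i$ are distinct, as are the $t_i$, and $k\geq m+1$ by Lemma~\ref{lem:diagonal}(i). Each form $s_it_i$ is regular at $P$ and $Q$.

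The product of the Wronskians of the $s_i$ and of the $t_i$ is a nonzero rational section of $\omega_Y^{k^2}$, regular away from $P$, $Q$, and $R$. It has order at least $-k(k-1)$ at each of $P$ and $Q$. By Lemma~\ref{lem:node}(iii), it has order at least $-2|\nu|$ at $R$. Comparing degrees gives $-2k^2\geq-2k(k-1)-2|\nu|$, so
\[3\leq m+1\leq k\leq|\nu|.\]
By Lemma~\ref{lem:partitions}, $B$ has genus three and $m\leq3$.

Put $a=\ord_R\Psi_Y$. Lemmas~\ref{lem:tail} and \ref{lem:node}(ii) give $a\geq1$. On the other hand, Lemma~\ref{lem:diagonal}(ii) at the three special points gives $-2(m+1)\geq a-3m$, that is, $m\geq a+2$. Therefore $m=3$, $a=1$, and $\ord_R\Psi_B=-3$. Equality holds in Lemma~\ref{lem:node}(ii), so the leading polynomial of $\Psi_B$ vanishes to order at least three at $1$. This contradicts Lemma~\ref{lem:tail}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:comb}]
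Follow the chain starting from $p$, where the order of $\Psi_{Y_1}$ is nonnegative. If the order is nonnegative on entering $Y_i$, then Lemmas~\ref{lem:spine} and \ref{lem:node}(i) show that it is at most $-2$ on leaving. By Lemma~\ref{lem:node}(ii), it is again nonnegative on entering the next component. We thus reach the final elliptic tail with a Petri relation of nonnegative order. Its leading polynomial has at least three monomials, and each corresponds to a box of $\nu$ by \eqref{eq:hook}. But $|\nu|\leq1$.
\end{proof}

We can now prove the pointed form of the main theorem.

\begin{Th}\label{thm:pointed}
For $g\geq6$, every component of $\Obs_{g,1}$ has codimension greater than $g/6$.
\end{Th}

\begin{proof}
Let $Z$ be a component of codimension $c\leq g/6$. If $c=0$, its closure contains every comb. Otherwise, take a comb of genus $g$ with $c$ tails of genus three, and let $X$ be the pointed curve obtained by removing those tails. Theorem~\ref{thm:degeneration}, applied to $X$, produces a comb in $\overline Z$. Both cases contradict Proposition~\ref{prop:comb}.
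\end{proof}

Since $\Obs_{g,1}$ contains the preimage of $\Obs_g$, Theorem~\ref{thm:main} follows from Theorem~\ref{thm:pointed} and Example~\ref{ex:gonal}.

\section{Hilbert Schemes and Special Loci}\label{sec:applications}

Throughout this section $g\geq6$.

\begin{Cor}\label{cor:hilbert}
If $C\notin\Obs_g$, then $H^1(N_{C/\mathbb P^r})=0$ for every nondegenerate embedding of $C$. Consequently, a component of the Hilbert scheme of smooth nondegenerate curves of degree $d$ whose image in $\M_g$ has codimension at most $g/6$ is generically smooth of dimension $(r+1)d-(r-3)(g-1)$.
\end{Cor}

\begin{proof}
For an embedding given by $(L,V)$, the bundle $N^\vee\otimes L$ is the kernel of the map from $V\otimes\mathcal O_C$ to the first jets of $L$. Thus $H^1(N)^\vee=H^0(N^\vee\otimes\omega_C)=\ker\mu=0$. The stated dimension is $\chi(N)$.
\end{proof}

Write $\M^r_{g,d}$ for the image of $\mathcal G^r_d$ in $\M_g$.

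\begin{Cor}\label{cor:brill-noether}
If $0<-\rho\leq g/6$, then every component of $\M^r_{g,d}$ has codimension exactly $-\rho$, and $\mathcal G^r_d$ is smooth at every point over its general curve.
\end{Cor}

\begin{proof}
By Steffen's theorem \cite{St}, every component has codimension at most $-\rho$. Its general curve is therefore unobstructed. Over this curve $\mathcal G^r_d$ is smooth of dimension $3g-3+\rho$, which gives the opposite inequality.
\end{proof}

\begin{Cor}\label{cor:theta}
Over the complement of $\Obs_g$, the locus of theta characteristics with exactly $r+1$ sections is smooth of codimension $\binom{r+1}2$ in the moduli space of spin curves, and $\operatorname{Sym}^2H^0(\theta)\to H^0(\omega_C)$ is injective for every theta characteristic $\theta$.
\end{Cor}

\begin{proof}
The locus has codimension at most $\binom{r+1}2$ \cite{Ha}, and its tangent space is annihilated by the image of the Gaussian map $\bigwedge^2H^0(\theta)\to H^0(\omega_C^2)$ \cite{Na}. A nonzero element of the kernel of this map is a Petri relation. So is a nonzero symmetric tensor that vanishes on the diagonal, since it vanishes there to even order.
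\end{proof}

Finally, let $\mathcal W^\nu$ be the locus of triples $(C,p,L)$ with $\deg L=g-1$ and partition exactly $\nu$, inside the universal Picard variety over $\M_{g,1}$.

\begin{Cor}\label{cor:weierstrass}
Over the complement of $\Obs_{g,1}$, every $\mathcal W^\nu$ is smooth of codimension $|\nu|$. In particular, if a numerical semigroup of genus $g$ has weight $w\leq g/6$, then every component of the corresponding locus of Weierstrass points is generically smooth of codimension $w$ in $\M_{g,1}$.
\end{Cor}

\begin{proof}
Locally, $\mathcal W^\nu$ is the preimage of a Schubert cell of codimension $|\nu|$ \cite[Section~3]{Pf}, so its codimension is at most $|\nu|$. Along a tangent vector to this preimage, all sections of all the twists $L(kp)$ extend. First-order deformations of $(C,p,L)$ are given by cocycles $D$ of first-order differential operators on $L$ whose symbol vanishes at $p$. The extension condition says that $D$ pairs to zero with every $\sum s_i\otimes t_i\in\mathcal P(L,p)$, the pairing being $\sum\operatorname{Res}(t_i\,Ds_i)$. By Serre duality, a nonzero tensor pairs to zero with all cocycles exactly when it is a Petri relation. Since $\dim\mathcal P(L,p)=|\nu|$ by \eqref{eq:hook}, the tangent space has codimension at least $|\nu|$. This proves the first statement.

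For $L=\mathcal O((g-1)p)$, the partition records the Weierstrass semigroup of $p$ and satisfies $\nu_0=g$ and $|\nu|=g+w$. The condition $\nu_0=g$ determines $L$, so $\mathcal W^\nu$ is the locus of pointed curves with this semigroup. Each of its components has codimension at most $w\leq g/6$ in $\M_{g,1}$, and so is not contained in $\Obs_{g,1}$ by Theorem~\ref{thm:pointed}.
\end{proof}

\end{document}
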